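# The extraordinary transition of the XY model on the half-space $\mathbb Z^2\times\mathbb N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour XY model on the three-dimensional half-space, with bulk coupling $\beta$ and a large surface coupling $K$. Metlitski predicted that its surface correlations cease to decay as a power at the bulk critical point $\beta_c$. We prove this without any assumption on the critical bulk. For $\beta<\beta_c$ the surface two-point function decays at least as a power. The exponent tends to zero, at an explicit rate, as $\beta\uparrow\beta_c$, and at $\beta_c$ the decay is slower than every power. The main technical tool removes the surface vortices in the presence of the bulk: the XY surface dominates a Gaussian field with random conductances.

## I. Introduction

The field theory of surface critical phenomena was developed by Diehl and Dietrich [1] for the semi-infinite $\phi^4$ model. Borji and Kopper [2,3] gave it a rigorous perturbative basis and identified its surface counter-terms; see also [4]. Their motivation is that one bulk universality class splits into several surface classes. These results hold order by order, for a massive theory in four dimensions. Beyond perturbation theory, the phase diagram of the semi-infinite Ising model has been studied in [5,6].

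For a continuous symmetry in three dimensions, even the qualitative picture was long unsettled. The basic example is the XY model, the fixed-length version of the two-component $\phi^4$ theory. When the bulk is disordered and $K$ is large, its surface is in a Berezinskii–Kosterlitz–Thouless (BKT) phase. The question is what becomes of this phase at $\beta_c$, that is, at the extraordinary transition. Simulations suggested long-range order [7]. Metlitski [8] then predicted by a renormalization group argument that the BKT exponent vanishes as $\beta\uparrow\beta_c$, and that correlations decay like $(\log|x|)^{-q}$ at $\beta_c$. This "extraordinary-log" behaviour has strong numerical support [9]. We know of no published proof of any part of it.

In the present work we prove that, for large $K$ and distant surface sites,
$$\langle\sigma_0\bar\sigma_x\rangle_{\beta_c,K}\ \ge\ |x|^{-C(\log\log|x|)^{-1/500}} .\tag{1}$$
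We also prove that the decay exponent is positive for $\beta<\beta_c$ and tends to zero as $\beta\uparrow\beta_c$.

The best lower bounds available so far come from discarding the bulk. They are powers with a fixed exponent, by the theorem of Fröhlich and Spencer [11]; see [12–15] for later work on the planar model. The planar model cannot give more [23], so (1) is an effect of the critical bulk.

The strategy has three parts.

1. We replace the XY surface by a real Gaussian field with random conductances. As in [11], spin waves give the vortices a core energy, scale by scale. The procedure uses only correlation inequalities, and is therefore insensitive to the bulk.
2. We show that on some arbitrarily large scales the correlations on a free face of a critical box decay more slowly than $r^{-4}$. This is a rigorous form of the relevance of the surface field, which is the starting point of [8].
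3. We attach such boxes weakly to the surface along Cantor sets. Each layer of boxes adds stiffness to the surface. The Gaussian modes needed to drive different layers are almost orthogonal, so a fixed $K$ supports arbitrarily many layers.

The prediction of [8] is established only in part. The bound (1) is weaker than $(\log|x|)^{-q}$, and we do not prove that the left-hand side tends to zero.

Section II collects the correlation inequalities. Sections III and IV treat the bulk and the surface separately. Section V introduces the trees that connect them. The results are stated and proved in Section VI, and Section VII deals with $\beta<\beta_c$. The vortices are removed in the Appendix.

## II. The model and the correlation inequalities

### A. Some notations

Each site of $\mathbb Z^2\times\mathbb N$ carries a spin $\sigma_x=e^{i\theta_x}$, and the Gibbs weight is $\exp\sum_{xy}J_{xy}\cos(\theta_x-\theta_y)$. Here $J_{xy}=K$ for nearest neighbours in the surface $\mathbb Z^2\times\{0\}$, and $J_{xy}=\beta$ for all other nearest neighbours. We write $G_{\beta,K}(x,y)=\langle\sigma_x\bar\sigma_y\rangle$ for the infinite-volume limit with free boundary conditions. The critical point $\beta_c$ is the supremum of the $\beta$ for which the model on $\mathbb Z^3$ has finite susceptibility.

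Distances between sites are taken in the supremum norm. The constants $c,C>0$ are absolute unless stated otherwise.

A *network* $\mathcal N$ is a finite graph whose edges carry ferromagnetic XY weights or Villain weights $V(\theta)=\sum_m\lambda^{m^2}e^{im\theta}$, with $0<\lambda<1$. Its two-point function is $G_{\mathcal N}$. Both kinds of weights are even, decrease on $[0,\pi]$ and have nonnegative Fourier coefficients. A Villain edge is a limit of chains of XY edges.

### B. The comparison inequality

We use the following form of the inequalities of Ginibre [16] and of Messager, Miracle-Solé and Pfister [17].

**Lemma 1.** *Let $\chi,\chi_i$ be continuous homomorphisms from $\Omega=\mathbb R^p\times\mathbb T^q$ to $\mathbb R/2\pi\mathbb Z$. Let $\mathcal A\ge\mathcal A'>0$ be quadratic forms on $\mathbb R^p$, and let $J_i\ge J_i'\ge0$. Define $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ by the weights*
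$$e^{-\frac12\mathcal A(\omega)+\sum J_i\cos\chi_i},\qquad e^{-\frac12\mathcal A'(\omega-\omega_0)+\sum J'_i\cos(\chi_i-\alpha_i)},$$
*where $\omega_0$ and the $\alpha_i$ are arbitrary. Then $|\langle e^{i\chi}\rangle'|\le\langle\cos\chi\rangle$.*

*Proof.* After a translation, $\omega_0=0$. Write the two configurations as $u-w$ and $u+w$. The quadratic terms couple $u$ and $w$ only through $(\mathcal A-\mathcal A')(u,w)$. With $s=\chi_i(u)-\alpha_i/2$ and $t=\chi_i(w)-\alpha_i/2$, the $i$-th pair of cosines equals
$$(J_i+J_i')\cos s\cos t+(J_i-J_i')\sin s\sin t .$$
In the same way $\cos\chi(u-w)-\cos(\chi(u+w)-\alpha)$ has the form $2\sin s\sin t$. Hence $\langle\cos\chi\rangle-\langle\cos(\chi-\alpha)\rangle'$ is the integral of a positive semidefinite kernel, for every $\alpha$. ∎

A constraint $\chi_i=0$ is the limit $J_i\to\infty$, and a linear constraint is a limit of quadratic forms. So $\langle\cos\chi\rangle$ decreases when couplings are lowered, and when a restriction to a closed subgroup of $\Omega$ is released. Second moments of linear forms increase under the same operations.

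### C. Inequalities for networks

- **(Lieb–Rivasseau inequality [18].)** Let $\mathcal H\subset\mathcal N$ be a subnetwork containing $x$. Let $\partial$ be a set of vertices of $\mathcal H$ which includes all those that meet an edge outside $\mathcal H$. If $y\in\partial$ or $y\notin\mathcal H$, then
$$G_{\mathcal N}(x,y)\le\sum_{z\in\partial}G_{\mathcal H}(x,z)\,G_{\mathcal N}(z,y).\tag{2}$$
By iteration, correlations on $\mathbb Z^3$ decay exponentially for $\beta<\beta_c$. Also, at $\beta_c$ every cube $\Lambda$ centred at $0$ satisfies
$$\sum_{y\in\partial\Lambda}G_\Lambda(0,y)\ge1 .\tag{3}$$

- **(Infrared bound [19].)** At $\beta_c$,
$$G_{\mathbb Z^3}(0,x)\le C/|x| .\tag{4}$$

- **(Reflection inequality [20,12].)** Let a subgraph of $\mathbb Z^3$ be symmetric under the reflection $*$ in a coordinate or diagonal plane. If $x$ and $y$ lie on the same side of the plane, then
$$G(x,y^*)\le G(x,y).\tag{5}$$

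To see (5), put $\theta_x=u_x-w_x$ and $\theta_{x^*}=u_x+w_x$, and treat a site on the mirror as a pair with infinite coupling. The difference of the two sides is $4\langle\sin u_x\sin u_y\sin w_x\sin w_y\rangle$. The weight is a series in the sines and cosines of the $u$'s and $w$'s with nonnegative coefficients, so this is nonnegative.

The next lemma uses the embedded Ising model, as in [21].

**Lemma 2.** *(i) For distinct vertices $x_i$ and an integer vector $m\neq0$ with zero sum,*
$$\Big\langle\prod_i\sigma_{x_i}^{m_i}\Big\rangle\le\sum_{i\ne i'}G(x_i,x_{i'}).$$
*(ii) For an odd, periodic, Lipschitz function $f$,*
$$|\langle f(\theta_{x_1}-\theta_{x_2})f(\theta_{y_1}-\theta_{y_2})\rangle|\le C_f\sum_{i,i'}G(x_i,y_{i'}).$$

*Proof.* Take the angles in $(-\pi,\pi]$. Given their absolute values, their signs $\tau_x$ form an Ising ferromagnet, so $\langle\tau_x\tau_y\rangle\ge0$. It follows that the density $\varrho$ of $\theta_x-\theta_y$ decreases on $[0,\pi]$. Integrating by parts and using $\sin(m\theta)/m\le\sin\theta$ gives $\int\varrho\cos m\theta\le\int\varrho\cos\theta$ for $m\ne0$.

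For (i), choose $i$ with $m_i\ne0$ and identify the other $x_{i'}$ to one vertex. This increases the left-hand side. Apply the last inequality and then (2).

For (ii), oddness gives $f(\theta_{x_1}-\theta_{x_2})=\alpha_1\tau_{x_1}+\alpha_2\tau_{x_2}$. The $\alpha_i$ depend only on the absolute values, and $|\alpha_i|\le C_f|\sin\theta_{x_i}|$. Now use $\langle\sin\theta_x\sin\theta_y\rangle=G(x,y)/2$. ∎

## III. The bulk theory with a free surface

We fix once and for all
$$a=3.1,\qquad M=2^{20},\qquad b=M^2/4=M^{1.9},\qquad\lambda=M^{-0.01}.$$
In this section all couplings equal $\beta_c$. Let $B_R=[-R,R]^2\times[0,R]$, and identify its bottom face with a subset of $\mathbb Z^2$.

**Proposition 1.** *For every large integer $R_0$ there are $R\in[R_0,R_0^5]$, a number $\mu\ge1$, and a power $L$ of $M$ with $R^{1/130}\le L\le R$, such that the following holds. Put $B=B_{64R}$ and $\Gamma(r)=\mu r^{-a}$. For distinct bottom sites of $B$,*
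$$G_B(u,v)\le\Gamma(|u-v|),\tag{6}$$
$$G_B(u,v)\ge c\,\Gamma(L)\qquad\text{if } u,v\in[-R,R]^2,\ |u-v|\le L .\tag{7}$$

*Proof.* Let $m(R)$ be the maximum of $|u-v|^aG_{B_R}(u,v)$ over the bottom face. We first show that $m(R)\ge R^{1/40}$ for large $R$.

Work in the box $[-R,R]\times[-2R,2R]\times[0,2R]$. Let $\Sigma$ and $\Sigma'$ be the sums of the spins on its bottom and top faces. Let $W$ be the mean spin on the segment $\{(0,t,R):|t|\le R\}$. By (3) and symmetry, $\langle\Sigma\bar W\rangle\ge1/6$. By (4), $\langle|W|^2\rangle\le CR^{-1}\log R$. Given the middle plane, the two halves of the box are independent mirror images. The Cauchy–Schwarz inequality therefore gives
$$\langle\Sigma\bar\Sigma'\rangle\ge\langle\Sigma\bar W\rangle^2/\langle|W|^2\rangle\ge cR/\log R .\tag{8}$$

Take $y=(s,t,0)$ and $y'=(s',t',2R)$. The horizontal mirror maps $y'$ to $(s',t',0)$. The two diagonal mirrors of the square cross-section, applied in succession, map it to $(-s',t',0)$. Each reflection brings the point to the side of $y$. By (4) and (5),
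$$G(y,y')\le\min\{C/R,\ m(2R)|w|^{-a}\},\qquad w=(s-s',\,s+s',\,t-t').$$
Since $a>3$, summation gives $\langle\Sigma\bar\Sigma'\rangle\le C+C(R\,m(2R))^{3/a}$. Comparison with (8) proves the claim, because $a/3-1=1/30$.

We also have $m(R)\le(2R)^a$. Hence some $R=64^jR_0\le R_0^5$ satisfies $m(64R)\le64^4m(R)$. Put $\mu=m(64R)$, which gives (6).

Let the maximum $m(R)$ be attained at distance $L_*$. Then $R^{1/124}\le L_*\le2R$. Translate the first point to $0$. By symmetry the second is $(L_*,t)$ with $t\ge0$. For $i,j\ge0$ with $i+j\le L_*$, three reflections towards $0$ move it as follows:
$$(L_*,t)\to(L_*,0)\to(L_*-j,j)\to(i,j).$$
Before each application of (5), we add to the box its mirror image. This at most triples its radius, which is initially $2R$. So $G_B(u,v)\ge m(R)L_*^{-a}$ whenever $u,v\in[-R,R]^2$ and $|u-v|\le L_*/2$. Take for $L$ the largest power of $M$ not exceeding $L_*/2$. ∎

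A *link of transmission $h$* is an XY network with two terminals whose correlation is $h$. We need links that reach a given even depth $z\ge4$.

By (3), a cube of side $z-2$ has a bottom site whose correlation with the centre is at least $cz^{-2}$. By the argument for (8), its correlation with the top site above it is at least $cz^{-4}$. Add a vertical bond at each end, and lower the couplings continuously. We obtain:

**Lemma 3.** *For $0<h\le cz^{-4}$ there is a link of transmission $h$ from $(u,0)$ to $(u,z)$. Its other sites have depth in $[1,z-1]$ and lie within horizontal distance $z$ of $u$.*

## IV. The surface theory

### A. The Gaussian surface

Let $U\subset\mathbb Z^2$ be a finite square and let $X_u\ge1$. For a real field $\phi$ put $\nabla\phi(u)=(\phi_{u+e_1}-\phi_u,\ \phi_{u+e_2}-\phi_u)$. For a vector field $F$ put
$$\mathcal E(F)=\sum_{u\in U}|F(u)|^2/X_u .$$
Consider the model with surface spins $e^{i\phi_u}$, $u\in U$, where $\phi$ has weight $e^{-\kappa\mathcal E(\nabla\phi)/2}$ and its constant mode is taken modulo $2\pi$. These spins are coupled as before to a finite piece $U\times[1,z]$ of the bulk. Let $G^X$ be its two-point function.

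**Proposition 2.** *There is a stationary random field $X\ge1$ on $\mathbb Z^2$ with the following properties.*

1. *$\mathbb EX_0^2\le2$.*
2. *For every $\ell\ge1$ there is a stationary field $1\le X^\ell\le X$, with range of dependence at most $\ell$, such that $\mathbb P(X_0\neq X_0^\ell)\le C/\ell$.*
3. *For every $\kappa$ there is $K(\kappa)$ such that, for $K\ge K(\kappa)$, all $\beta,U,z$ and all $x,y\in U$,*
$$G_{\beta,K}(x,y)\ge\mathbb E\,G^X(x,y).$$

The proof is in the Appendix. Write $\bar X=\mathbb EX_0$. Properties 1 and 2 with $\ell=s^{2/3}$ give, for weights $|w_u|\le1$ supported in a square of side $s$,
$$\mathbb E\Big|\sum_uw_u(X_u-\bar X)\Big|\le Cs^{5/3}.\tag{9}$$

### B. Squares and flows

Until the Appendix, a *square* is a set $M^jv+\{0,\dots,M^j-1\}^2$ with $v\in\mathbb Z^2$. We write $f_Q$ for the mean of $f$ over $Q$.

Let $Q=I_1\times I_2$ have side $s$. Let $Q'=I_1'\times I_2'$ be a subsquare of side $s/M$, or an adjacent square of side $s$. Denote by $p_I$ and $P_I$ the density and the distribution function of the uniform law on $I$. The flow
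$$\psi(u)=\big((P_{I_1}-P_{I_1'})(u_1)\,p_{I_2}(u_2),\ \ p_{I_1'}(u_1)\,(P_{I_2}-P_{I_2'})(u_2)\big)\tag{10}$$
satisfies $\langle\psi,\nabla\phi\rangle=\phi_{Q'}-\phi_Q$. It is supported in the smallest rectangle containing $Q\cup Q'$, and $|\psi|\le C/s$. On any square of side $s'\le s/M$ it oscillates by at most $Cs'/s^2$.

## V. Trees, forests and weight factors

### A. Trees and forests

Let $B,R,L,\Gamma$ be as in Proposition 1. Write $L=M^{J+5k}$, where $k$ is large and $J\ge10j_0$ for some integer $j_0\ge1$.

- The *full tree* of a square of side $L$ has this square as its root. Its nodes of height $j$ are squares of side $M^j$. For $j\ge1$ such a node consists of $M^2$ subsquares, indexed by $\{0,\dots,M-1\}^2$.
- If $j_0<j\le J$ or $j>J+2k$, the node is *branching*. Its children are the $b$ subsquares with both indices even. Otherwise its only child is the subsquare with index $(M/2,M/2)$.
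- Nodes of height $0$ are *leaves*, and nodes of height $J$ are *hubs*. The nodes of height greater than $J$, with the edges to their children, form the *crown*.
- A *tree* consists of at least half of the leaves of a full tree, together with their ancestors.
- A *forest* is a family of trees whose roots are distinct, lie in $[-R,R]^2$, and have their lower left corners in $\rho L\mathbb Z^2$. Here $\rho=M^{10k}$.

Distinct nodes of height $j$ are at distance at least $M^j$. The hubs cover a fraction at most $b^{3k}M^{-10k}=M^{-4.3k}$ of the root.

The *network of a forest* consists of $B$ and one extra spin for each node. Parent and child are joined by a Villain edge with parameter $\lambda$. Each leaf $u$ is joined to the bottom site $u$ of $B$ by its own link of transmission $h$.

Let $N_j$ be the number of leaves below a node of height $j$ in a full tree. Put
$$A_j=h\lambda^jN_j,\qquad\varepsilon_j=A_j^2\,\Gamma(M^j).$$
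We fix $h$ by requiring $\varepsilon_J=\varepsilon_*$, where $\varepsilon_*$ is a small absolute constant. The ratio $\varepsilon_j/\varepsilon_{j-1}$ is $M^{0.68}$ at branching heights and $M^{-3.12}$ at the others. Therefore
$$h\le M^{-0.15J},\qquad\sum_j\varepsilon_j\le C\varepsilon_*,\qquad\varepsilon_{J+5k}=\varepsilon_*M^{-4.2k}.\tag{11}$$

### B. Inequalities

The first inequality is a Carleson embedding.

**Lemma 4.** *Let $\mathcal Q$ be a set of nodes of positive height in a tree. Suppose that $X\ge1$, and that $X_Q\le T$ for all $Q\in\mathcal Q$. Then*
$$\sum_{Q\in\mathcal Q}|Q|\,(|F|_Q)^2\le CT^2\sum_{u\in\bigcup\mathcal Q}|F(u)|^2/X_u .$$

*Proof.* Let $f^*(u)$ be the largest $X$-weighted mean of $|F|/X$ over the squares of $\mathcal Q$ that contain $u$. Then $|F|_Q\le Tf^*$ on $Q$. The sets obtained by removing from each $Q$ its children are disjoint, and they have size at least $\frac34|Q|$. So the left-hand side is at most $\frac43T^2\sum_uf^*(u)^2X_u$. Apply Doob's maximal inequality. ∎

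The next lemma shows that the forest responds linearly to the box. Let $\mathcal S$ be a set of nodes that is closed under taking descendants. Let $G_{\mathcal S}$ refer to the network in which only the nodes of $\mathcal S$ are kept.

A *terminal* is either a maximal node of $\mathcal S$, or the site of $B$ attached to a leaf that is not in $\mathcal S$. For a node $P$ of height $j$, let $w_P=h\lambda^j$ and let $U_P$ be the set of its leaves. For a site $u$, let $w_u=1$ and $U_u=\{u\}$.

**Lemma 5.** *For distinct terminals $P$ and $P'$,*
$$\tfrac12w_Pw_{P'}\!\!\sum_{u\in U_P,\,v\in U_{P'}}\!\!G_B(u,v)\ \le\ G_{\mathcal S}(P,P')\ \le\ 4w_Pw_{P'}\!\!\sum_{u\in U_P,\,v\in U_{P'}}\!\!\Gamma(|u-v|).$$
*Adding a branching node of height $j$ multiplies the partition function by at most $1+C\varepsilon_{j-1}$.*

*Proof.* Put $k_P=\prod_{i<j}(1+4b\varepsilon_i/\lambda)$ for a node of height $j$, and $k_P=1$ for a site. By (11), $k_P\le\sqrt2$. We prove the upper bound with $2k_Pk_{P'}$ in place of $4$, by induction on $|\mathcal S|$.

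Suppose that $P$ is a node, and let $\mathcal S'=\mathcal S\setminus\{P\}$. If $P$ is the leaf $u$, then $G_{\mathcal S}(P,P')=h\,G_{\mathcal S'}(u,P')$. If $P$ has height $j\ge1$ and children $P_i$, then (2) gives
$$G_{\mathcal S}(P',P)\le\sum_iG_{\mathcal S'}(P',P_i)\,G_{\mathcal S}(P_i,P).$$
Apply (2) again, to the subnetwork made of $\mathcal S'$ and the edge $PP_i$:
$$G_{\mathcal S}(P_i,P)\le\lambda+\sum_{i'\ne i}G_{\mathcal S'}(P_i,P_{i'})\le\lambda+4b\varepsilon_{j-1}.$$
This completes the induction step in this case.

Suppose now that both terminals are sites, $u$ and $v$. Add the nodes of $\mathcal S$ to $B$ in order of increasing height. Leaves do not change $G(u,v)$. By two applications of (2), adding a node $Q$ of height $j\ge1$ with children $Q_i$ increases it by at most
$$\sum_{i,i'}G(u,Q_i)\,G(Q_{i'},v)\le CA_j^2\,\Gamma(d(u,Q))\,\Gamma(d(v,Q)).$$
The correlations on the left are those before $Q$ is added, so the induction hypothesis applies to them. Both distances are at least $M^j$, and the larger is at least $|u-v|/3$. Since $a>2$, the sum over all nodes of height $j$ is at most $C\varepsilon_j\Gamma(|u-v|)$. With (6) and (11) we get $G_{\mathcal S}(u,v)\le2\Gamma(|u-v|)$.

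For the lower bound, expand the Villain weights at a node $P$ of height $j\ge1$ in Fourier series. All terms are nonnegative, so
$$G_{\mathcal S}(P,P')\ge\frac{\lambda}{D_P}\sum_iG_{\mathcal S'}(P_i,P'),\qquad D_P=\sum_{m:\,\sum m_i=0}\lambda^{\sum m_i^2}\Big\langle\prod_i\sigma_{P_i}^{m_i}\Big\rangle_{\mathcal S'} .$$
Here $D_P$ is the ratio of the two partition functions. It equals $1$ if $P$ has one child. In general $D_P\le1+C\varepsilon_{j-1}$, by Lemma 2(i) and the upper bound. Iterate down to the sites, and use $G_{\mathcal S}\ge G_B$ there. ∎

### C. The weight factors

Attach to each hub $Q$ a vector $r_Q\in\mathbb R^2$. We call these vectors *admissible* if each $r_Q$ is within $L/M$ of the vector from the centre of the root to the centre of $Q$.

For $\xi\in\mathbb R^2$, insert the phase $\xi\cdot r_Q$ in the Villain edge from $Q$ to its parent. Let $Z(\xi)$ be the resulting partition function. The *weight factor* of the forest is $\mathcal F(\xi)=Z(\xi)/Z(0)$.

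**Lemma 6.** *For a forest of $t$ trees with admissible vectors, $\mathcal F(\xi)=E\cos(\xi\cdot\Pi)$ for a random vector $\Pi$ satisfying*
$$E(\xi\cdot\Pi)^2\ge c\,t\,M^{-4.2k}L^2|\xi|^2,\qquad E|\Pi|^4\le CR^{12}.$$

*Proof.* Expand the edges of the crowns in Fourier series. This gives a symmetric probability law on integer charges $q_Q$ at the hubs, with zero sum in each tree. Then $\Pi=\sum_Qq_Qr_Q$. Differentiation in a single phase gives $Eq_Q^4=\langle V''''/V\rangle\le C$, which proves the second bound.

Write $\Pi=\sum_{\mathcal T}\Pi_{\mathcal T}$ as a sum over trees. By Lemma 5, adding the crown of one tree $\mathcal T$ multiplies the partition function by at most
$$\exp\Big(C\sum_{i=1}^{3k}b^{3k-i}\varepsilon_{J+2k+i-1}\Big)\le\exp\big(C\varepsilon_*M^{(5.7-6.24)k}\big)\le2 .$$
Let $\mathcal S$ consist of all nodes outside this crown, and let $Q\neq Q'$ be hubs of $\mathcal T$. The probability that the charges in $\mathcal T$ are exactly $\delta_Q-\delta_{Q'}$ is at least
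$$\tfrac12\lambda^{10k}G_{\mathcal S}(Q,Q')\ge c\,(h\lambda^{J+5k})^2\,|U_Q||U_{Q'}|\,\Gamma(L),$$
by Lemma 5 and (7). Let $\nu(Q)$ be the proportion of the leaves of $\mathcal T$ that lie in $Q$. Summing over $Q$ and $Q'$ gives
$$E(\xi\cdot\Pi_{\mathcal T})^2\ge c\,\varepsilon_{J+5k}\operatorname{Var}_\nu(\xi\cdot r_Q).$$

If $r_Q$ is within $L/M$ of a given line, then the child of the root containing $Q$ has its centre within $4L/M$ of the corresponding line. This holds for a fraction at most $14/M<1/4$ of the children in the full tree. Since $\mathcal T$ keeps half of the leaves, such hubs have $\nu$-mass at most $1/2$. Hence the variance is at least $cL^2|\xi|^2$, and (11) gives
$$E(\xi\cdot\Pi_{\mathcal T})^2\ge cM^{-4.2k}L^2|\xi|^2 .$$

It remains to bound the cross terms. For hubs in two different trees, $Eq_Qq_{Q'}$ is, up to sign, the correlation of $V'/V$ on their two parent edges. Apply Lemma 2(ii). Then apply (2) twice to remove both crowns, and use Lemma 5. For trees at distance $d$ this gives $|Eq_Qq_{Q'}|\le Cb^{6k}(L/d)^a$. The cross terms involving a given tree therefore sum to at most
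$$Cb^{12k}\rho^{-3}L^2|\xi|^2=CM^{-7.2k}L^2|\xi|^2,$$
which is negligible for large $k$. ∎

## VI. Results and proofs

**Theorem 1.** *There are $K_*<\infty$ and $\epsilon_1>0$ with the following property. Let $0<\epsilon\le\epsilon_1$ and $N(\epsilon)=\exp\exp(\epsilon^{-500})$. If $K\ge K_*$ and $\beta\ge\beta_c-1/N(\epsilon)$, then all distinct surface sites satisfy*
$$G_{\beta,K}(x,y)\ge N(\epsilon)^{-1}|x-y|^{-\epsilon}.$$

Let $\eta^-(\beta,K)$ and $\eta^+(\beta,K)$ be the lower and upper limits of $-\log G_{\beta,K}(0,x)/\log|x|$ as $x\to\infty$ in the surface.

**Theorem 2.** *For every $\beta<\beta_c$ and every $K<\infty$, we have $\eta^-(\beta,K)>0$.*

**Corollary 1.** *Let $K\ge K_*$. Then (1) holds for large $|x|$, so that $\eta^+(\beta_c,K)=0$. For $\beta<\beta_c$ close to $\beta_c$,*
$$0<\eta^-(\beta,K)\le\eta^+(\beta,K)\le\Big(\log\log\frac1{\beta_c-\beta}\Big)^{-1/500}.$$

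**Remarks.**

- For $K\le\beta_c$, (4) gives $\eta^-(\beta_c,K)\ge1$. So the critical bulk has at least two distinct surface phases.
- The proof uses only a slab of thickness $N(\epsilon)$.
- By Lemma 1, Theorem 1 also holds for a plane of strong couplings inside $\mathbb Z^3$, which is the setting of [10].

### A. Proof of Theorem 1

*Outline of the proof.* We stack $n$ layers of critical boxes and link each layer to the surface through forests. We then show that $\mathcal E$ controls the edges of all these forests at once, with a constant independent of $n$. For this, the mean gradient over a large square must be subtracted on the crown edges. It reappears as the argument $\xi$ of the weight factors, which confine it. Finally we spread a unit flow from $x$ to $y$ evenly over the $n$ layers.

Fix a large $k$ and put
$$\delta=2^{-k}=M^{-0.05k},\qquad n=\rho^2M^{4.25k}=2^{485k}.$$
We first take $\beta=\beta_c$.

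#### 1. The layers

Put $s_0=1$ and $z_1=4$. For $i=1,\dots,n$, let $\bar s=\max(s_{i-1},n)$ and make the following choices.

- Apply Proposition 1 with $R_0=\bar s^{6000}$ to obtain $R$ and $L=M^{J+5k}$. Then $M^J\ge\bar s^{40}$.
- Let $j_0$ be the least integer with $M^{j_0}\ge10z_i$.
- Let $\bar R$ be the least power of $M$ above $200\max(R,\rho L)$.
- Put $s_i=\bar R^{40}$ and $z_{i+1}=z_i+64R+2$.

By induction $z_i\le\bar s$. Hence $J\ge10j_0$, and by (11) Lemma 3 provides links of transmission $h$ to depth $z_i$. Moreover $s_i\le\bar s^{\,C}$, so
$$\log s_n\le e^{Cn}.\tag{12}$$

Call the squares of side $s_i$ the *$i$-squares*. Divide each of them into cells of side $\bar R$. Centre a copy of $B$ on every cell, with its bottom face at depth $z_i$, and consider all the roots allowed for this copy. An $i$-square then contains between $c$ and $C$ times $s_i^2/(\rho L)^2$ roots.

The hubs of the full trees of layer $i$ have density at most $C\rho^{-2}M^{-4.3k}=C\delta/n$. So the union $\mathcal H$ of the hubs of all layers is a deterministic set of period $s_n$ and density at most $C\delta$.

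The links of layer $i$ project into its hubs, and they are mutually disjoint. An $i$-square is either contained in a hub of a deeper layer or disjoint from all such hubs. In the second case we call it *free*. The boxes and links of all free squares fit into the half-space without overlap.

#### 2. The good squares

Let $E_i$ be the operator of averaging over $i$-squares, and put $X_i=E_iX$. For an edge $e$ from a node to its child, let $\psi_e$ be the flow (10). For a crown edge of layer $i$ put
$$d_e=\bar X^{-1}\sum_u\psi_e(u)X_{i-1}(u)\in\mathbb R^2,$$
and for the other edges put $d_e=0$. Let $r_Q$ be the sum of the $d_e$ along the path from the root to the hub $Q$. If $X$ were equal to $\bar X$ everywhere, $r_Q$ would be the vector between the two centres.

Call a leaf *good* if $X_Q\le T$ for all its ancestors $Q$. Call a root *good* if at least half of its leaves are good and its vectors $r_Q$ are admissible.

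By Wiener's maximal ergodic inequality, a leaf is bad with probability at most $C/T$. By (9), admissibility fails with probability at most $Cb^{3k}L^{-1/3}$. We can therefore fix an absolute $T$ such that every root is good with probability at least $3/4$.

Call an $i$-square $S$ *good* if $X_S\le4$ and at least half of its roots are good. Replacing $X$ by $X^\ell$ with $\ell=\sqrt{s_i}$ changes the status of a given root with probability at most $CL^2/\ell$. After the replacement, roots at distance greater than $\ell$ are independent. The inequalities of Markov and Chebyshev, together with (9), give
$$\mathbb P(S\text{ is not good})\le C/\bar R\le\delta^2.\tag{13}$$

Fix $x\ne y$ and put $r=|x-y|$. Add up the flows (10) along the increasing squares containing $x$, until their side is at least $r$. Pass to the square of the same size containing $y$, and descend to $y$. The resulting flow $\Psi$ is supported within distance $Cr$ of $x$. By the properties of (10), for all $i\le n$,
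$$\langle\Psi,\nabla\phi\rangle=\phi_y-\phi_x,\qquad|\Psi(u)|\le\frac C{1+d(u,\{x,y\})},\qquad\|\Psi-E_i\Psi\|_2^2\le C\log s_n .\tag{14}$$

Choose $U$ in Section IV to be a union of $n$-squares that contains $x$, $y$ and the support of $\Psi$. An $i$-square in $U$ is *used* if it is free, good, and at distance at least $s_n$ from $x$ and $y$. In each used square we keep the boxes, the trees formed by the good leaves of the good roots, and the links of these leaves. We delete every other bulk bond.

#### 3. The quadratic form

Let $F=\nabla\phi$ and $F_i=E_iF$. For a used square $S$, and for an edge $e$ of one of its trees, define
$$\xi_S=\bar XF_S/X_S,\qquad\eta_e=\langle\psi_e,F\rangle-d_e\cdot\xi_S .$$
We claim that
$$\sum_e\eta_e^2+\frac1n\sum_S|S|\,|\xi_S|^2\le C\,\mathcal E(F),\tag{15}$$
with $C$ independent of $k$.

Put $H_i=F_{i-1}-X_{i-1}F_i/X_i$. Expanding the square gives
$$\sum_u\frac{|H_i|^2}{X_{i-1}}=\sum_u\frac{|F_{i-1}|^2}{X_{i-1}}-\sum_u\frac{|F_i|^2}{X_i}.\tag{16}$$
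In particular $\sum_u|F_i|^2/X_i\le\mathcal E(F)$ for each $i$. This bounds the second sum in (15).

For an edge below the crown with parent $Q$, we have $\eta_e^2\le C|Q|(|F|_Q)^2$. The hubs in the used squares of all layers are disjoint. By Lemma 4, these edges contribute at most $C\mathcal E(F)$ in total.

For a crown edge of layer $i$,
$$\eta_e=\langle\psi_e,H_i\rangle+\langle\psi_e-E_{i-1}\psi_e,F\rangle .$$
Apply Lemma 4 to the first term with the weight $X_{i-1}$, which has the same means as $X$ over the crown nodes. Apply it to the second term with the weight $X$. The crown edges of layer $i$ contribute at most
$$C\sum_u|H_i|^2/X_{i-1}+C(s_{i-1}/M^J)^2\,\mathcal E(F).$$
The first terms telescope by (16), and $(s_{i-1}/M^J)^2\le1/n$. This proves (15).

Define $t_0$ by $\lambda=e^{-t_0/2}$. By (15) there is an absolute $\kappa$ such that
$$\kappa\,\mathcal E(F)\ge\mathcal E(F)+\frac1{t_0}\sum_e\eta_e^2+\frac1n\sum_S|S|\,|\xi_S|^2.\tag{17}$$
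We set $K_*=K(\kappa)$.

#### 4. Releasing the constraints

Let $\mathbf 1_i$ be the indicator of the union of the used $i$-squares. Put
$$\Psi'=\frac1n\sum_{i=1}^n(\Psi-\mathbf 1_iE_i\Psi),\qquad v_S=\frac{X_S}{n\bar X}\sum_{u\in S}\Psi(u).$$
Then
$$\phi_y-\phi_x=\langle\Psi',F\rangle+\sum_Sv_S\cdot\xi_S .\tag{18}$$
The remaining bulk bonds see $\phi$ only at the leaves. For a leaf $u$ in $S$,
$$\phi_u=\vartheta+\sum_e(\eta_e+d_e\cdot\xi_S)\pmod{2\pi},\tag{19}$$
where $\vartheta$ is the mean of $\phi$ over the root and the sum runs from the root to $u$.

Replace $\kappa\mathcal E$ by the right-hand side of (17). Write the observable as in (18) and the leaf angles as in (19). The model is now expressed in the real variables $F(u),\eta_e,\xi_S$, the root angles $\vartheta$ and the bulk angles, restricted to a closed subgroup. We release this restriction. By Lemma 1, both operations lower the correlation.

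In the released model the $F(u)$ are independent Gaussian vectors with covariance $X_u\,\mathrm{Id}$. The $\eta_e$ are Gaussian increments along the trees, so they produce exactly the Villain edges of Section V. After integration over the forests and the bulk, the $\xi_S$ are independent of each other and of $F$. The density of $\xi_S$ is proportional to
$$e^{-|S||\xi|^2/2n}\prod_{\text{cells of }S}\mathcal F(\xi).$$

Let $\mathcal C$ be the sum, over the cells of $S$, of the covariance matrices of $\Pi$. Since $S$ is good, Lemma 6 gives
$$\frac{c|S|}{\delta n}=c\rho^{-2}M^{-4.2k}|S|\le\mathcal C\le C\bar R^6|S| .$$
For $|\xi|\le\bar R^{-7}$, Taylor's formula and the fourth moment bound show that the product of the weight factors lies between $e^{-\xi\cdot\mathcal C\xi}$ and $e^{-\xi\cdot\mathcal C\xi/4}$. Outside this ball the product is at most $1$. That region is negligible, because the Gaussian factor there is at most $\exp(-\bar R^{60})$. Consequently
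$$\langle|\xi_S|^2\rangle\le\frac{C\delta n}{|S|},\qquad\langle(v_S\cdot\xi_S)^2\rangle\le\frac{C\delta}n\sum_{u\in S}|\Psi(u)|^2\le1 .$$
The last inequality uses (14) and the distance from $S$ to $x$ and $y$.

The $\xi_S$ have symmetric laws, and $\langle\cos Y\rangle\ge e^{-\langle Y^2\rangle}$ whenever $\langle Y^2\rangle\le1$. From (18) we obtain
$$G^X(x,y)\ge\exp\Big(-\tfrac12\sum_uX_u|\Psi'(u)|^2-C\delta\|\Psi\|_2^2\Big).\tag{20}$$

#### 5. Averaging over $X$

By convexity,
$$\mathbb E\sum_uX_u|\Psi'(u)|^2\le\frac1n\sum_{i=1}^n\Big(2\|\Psi-E_i\Psi\|_2^2+\sum_u|\Psi(u)|^2\,\mathbb E\big[X_u(1-\mathbf 1_i(u))\big]\Big).$$
We estimate the last sum by (14), according to the reason why a square is not used.

- Squares close to $x$ or $y$ contribute at most $C\log s_n$.
- Squares that are not free lie in $\mathcal H$. They contribute at most $C\delta\log r+C\log s_n$.
- Squares that are not good contribute at most $C\delta\|\Psi\|_2^2$, by (13) and $\mathbb EX_0^2\le2$.

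Also $\|\Psi\|_2^2\le C+C\log r$. Proposition 2, (20) and Jensen's inequality now give
$$-\log G_{\beta,K}(x,y)\le C_1\delta\log r+C\log s_n .\tag{21}$$

Criticality entered only through Proposition 1 and Lemma 3. The upper bound (6) persists when $\beta$ decreases. In a finite box, $|\partial_\beta G|$ is at most the number of bonds. Since $s_i=\bar R^{40}$, the lower bounds also persist, up to a factor $2$, for $\beta\ge\beta_c-1/s_n$. So (21) holds in this range, and for $\beta>\beta_c$ by monotonicity.

Choose the least $k$ with $C_12^{-k}\le\epsilon$. Then $n\le C\epsilon^{-485}$, and (12) gives $s_n^C\le N(\epsilon)$ for small $\epsilon$. This proves Theorem 1. ∎

### B. Proof of Corollary 1

For (1), take $\epsilon=(\frac12\log\log|x|)^{-1/500}$, so that $\log N(\epsilon)=\sqrt{\log|x|}$. For the bound on $\eta^+$, choose $\epsilon$ with $N(\epsilon)=1/(\beta_c-\beta)$. The positivity of $\eta^-$ is Theorem 2. ∎

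## VII. The subcritical bulk

Theorem 2 extends the bound of McBryan and Spencer [23] to a surface coupled to a disordered bulk. In this section constants depend on $\beta$ and $K$.

*Proof of Theorem 2.* Let $\Sigma_r$ be the set of sites of the half-space with $|x|=r$. Identify each $\Sigma_{4^j}$ to a single vertex. This increases $G(0,x)$, and the correlation then factorizes over the shells. It suffices to show that the correlation between $\Sigma_r$ and $\Sigma_{4r}$ is at most $1-c$.

Let $\varpi(\alpha)$ be the partition function of the shell with angle $0$ on $\Sigma_r$ and angle $\alpha$ on $\Sigma_{4r}$. Since $\varpi\le\varpi(0)$, it is enough to prove that $\varpi(\alpha)\ge(1-C\alpha^2)\varpi(0)$.

Put $f(u)=(|u|-r)/3r$ and substitute $\theta_u\to\theta_u+\alpha f(u)$. This turns $\alpha$ into phases on the bonds. Now pin the new surface angles to $0$ by a growing field. By Lemma 1, the derivative of $\log(\varpi(\alpha)/\varpi(0))$ in this field is nonpositive. Hence
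$$\frac{\varpi(\alpha)}{\varpi(0)}\ge e^{-CK\alpha^2}\,\frac{Z(\alpha f)}{Z(0)},$$
where $Z(g)$ is the partition function of the interior of the shell with angles $g$ on its whole boundary.

The function $Z$ has nonnegative Fourier coefficients. So the last ratio is at least $1-\alpha^2H/2$, where $H=-\partial_\alpha^2\log Z(\alpha f)|_{\alpha=0}$. Invariance of $Z$ under global rotations gives
$$H=\frac{\beta^2}2\sum_{uu',\,vv'}\langle\sin\theta_{u'}\sin\theta_{v'}\rangle\,(f(u)-f(v))^2 .$$
The sum runs over bonds from boundary sites $u,v$ to interior sites $u',v'$.

A field along the first spin axis decreases the correlations of the second components [24]. So the expectation is at most $\frac12G_{\mathbb Z^3}(u',v')\le Ce^{-c|u-v|}$. The boundary has at most $Cr^2$ sites and $f$ is $r^{-1}$-Lipschitz. Therefore $H\le C$. ∎

## Appendix: Removal of the surface vortices

We prove Proposition 2. The bulk is finite and stays unchanged throughout. The surface is a large finite box containing $U$.

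### 1. From XY to Villain

Fix $K'$. The Villain weight $\sum_me^{-m^2/2K'}e^{im\theta}$ is the convolution of the normalized XY weight with the function whose Fourier coefficients are $e^{-m^2/2K'}I_0(K)/I_m(K)$.

The ratios $I_0(K)/I_m(K)$ decrease to $1$ as $K\to\infty$, and for $K\ge1$ they are at most $C2^{|m|}|m|!$. So this function converges uniformly to the Villain weight, and it is positive for large $K$. A Villain edge is then a mixture of XY edges with phases. By Lemma 1 we may replace the surface by a Villain surface with $K'$ as large as we wish.

### 2. States and moves

A *state* consists of a connected spanning graph of *open* surface edges, conductances $c_e>0$ on these edges, and a set $A$ of plaquettes. A face of the open graph is *active* if it contains a plaquette of $A$.

The model of a state has real variables $\omega_e$ with weight $\exp(-\frac12\sum c_e\omega_e^2)$. They satisfy $\omega_e=d\theta_e$ modulo $2\pi$, and their circulation vanishes around every bounded inactive face. The Villain surface is the state with all edges open, $c_e=K'$, and all plaquettes in $A$.

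We use two moves. The first deletes an edge between two different bounded faces, at least one of which is active. The graph stays connected. Since constraints are only released, $G(x,y)$ decreases. The second move is the following.

**Lemma 7.** *Let $\gamma$ be a function on the faces. Suppose that it equals $1$ on an active face $\mathsf f$, and $0$ on the other active faces and on the outer face. Put $s=2\pi^2/\sum_e(\nabla_e\gamma)^2c_e^{-1}$. If $s\ge2$ and $2e^{-s/2}\le p\le1$, then*
$$G\ge(1-p)\,G_0+p\,G'.$$
*Here $G_0$ refers to the state in which $\mathsf f$ is made inactive, and $G'$ to the state in which the conductances on the support of $\nabla\gamma$ are halved.*

*Proof.* Let $2\pi v$ be the circulation around $\mathsf f$, so that $v\in\mathbb Z$. Summation by parts gives $2\pi v=\sum_e\pm\,\omega_e\nabla_e\gamma$. We use this formula to extend $v$ to a linear form in $\omega$. By the Cauchy–Schwarz inequality,
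$$2sv^2\le\sum_{e:\,\nabla_e\gamma\ne0}c_e\omega_e^2 .$$

Multiply the weight by $e^{sv^2/2}$, and mark the new model by a double prime. Its quadratic form dominates both the halved form and $sv^2$. Lemma 1 gives $G''\ge G'$ and $\langle v^2\rangle''\le1/s\le1/2$. Let $\pi$ and $\pi''$ be the laws of $v$ in the two models. Then $\pi''(0)\ge1/2$, so $\pi(v)\le p\,\pi''(v)$ for $v\ne0$.

The conditional correlation $G_v$ given $v$ is the same in both models, and $G_v\le G_0$ by Lemma 1. Hence
$$G_0-G=\sum_v\pi(v)(G_0-G_v)\le p\,(G_0-G'').\qquad∎$$

We read Lemma 7 as the toss of a coin that fails with probability $p$. After any finite sequence of moves, the initial correlation is at least the expectation of the final one.

### 3. The multiscale process

We use independent coins with a small failure probability $p$, and a large constant $T_1$. Both are absolute.

First apply Lemma 7 to every plaquette, with $\gamma$ its indicator. All conductances stay at least $K'/4$. The set $A_0$ of failures is Bernoulli with parameter $p$.

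Put $\ell_m=100^m$. Following the island method of Gács (see [22]), call a nonempty set $I\subset A_m$ an *island* if its diameter is at most $\ell_m$ and its distance to $A_m\setminus I$ exceeds $20\ell_m$. Let $g_I$ be its first plaquette in lexicographic order. For a plaquette $g$ define
$$Y_m(g)=1+\sum_{j<m}\ell_j^5\,\mathbf 1\{d(g,A_j)\le10\ell_j\}.$$

At stage $m$ we treat each island $I$ of $A_m$ as follows.

1. By the first move, merge all faces that meet the smallest rectangle containing $I$.
2. If the sum of $Y_m$ over the annulus $5\ell_m\le d(g,g_I)\le9\ell_m$ is at most $T_1\ell_m^2$, apply Lemma 7 to the merged face. Use a fresh coin attached to $(g_I,m)$.

The set $A_{m+1}$ is $A_m$ without the islands whose coin succeeded.

We check that step 2 is allowed. By induction, a face last enlarged at stage $j$ contains a plaquette of $A_j$ and has diameter at most $2\ell_j$. Let $\gamma$ be a function of the distance from a face to $g_I$. We take it equal to $1$ up to $6\ell_m$, equal to $0$ beyond $7\ell_m$, and linear in between. It vanishes on all other active faces. Its gradient is supported at distances between $6\ell_m$ and $8\ell_m$, so different islands do not interfere.

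Let $e$ be an edge of a plaquette $g$ in this region, and let $j<m$ be the largest index with $d(g,A_j)\le10\ell_j$. Take $j=0$ if there is none. Then $c_e\ge K'2^{-j-3}$, and the faces adjacent to $e$ have diameter at most $2\ell_j$. Therefore
$$\frac{(\nabla_e\gamma)^2}{c_e}\le\frac{C\,Y_m(g)}{K'\ell_m^2}.$$
This gives $s\ge cK'/T_1$, and Lemma 7 applies for large $K'$.

These rules define a stationary process on all of $\mathbb Z^2$. Stage $m$ increases its range of dependence by at most $21\ell_m$. So both $Y_m(g)$ and the event $g\in A_m$ depend only on the coins within distance $\ell_m/4$ of $g$.

Let $p_m=\mathbb P(g\in A_m)$. If $g\in A_{m+1}$, then $g\in A_m$ and one of the following occurs.

- Another point of $A_m$ lies at a distance in $(\ell_m/2,\,21\ell_m]$ from $g$.
- The sum of $Y_m$ over the plaquettes at distances in $[4\ell_m,10\ell_m]$ from $g$ exceeds $T_1\ell_m^2$.
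- A fresh coin fails.

By independence and Markov's inequality,
$$p_{m+1}\le p_m\big(C\ell_m^2p_m+C\,\mathbb EY_m/T_1+p\big).$$
If $p_j\le p\,\ell_j^{-14}$ for all $j\le m$, then $(\mathbb EY_m^2)^{1/2}\le1+C\sqrt p$. For large $T_1$ and small $p$ the bracket is then at most $100^{-14}$. Hence $p_m\le p\,\ell_m^{-14}$ for all $m$.

Let $X_u$ be the value of $Y_\infty$ at the plaquette with lower left corner $u$. Property 1 follows. Property 2 holds with $X^\ell=Y_m$, where $\ell_m\le\ell<\ell_{m+1}$.

### 4. The Gaussian comparison

Fix a large $m$, and take the surface box so large that the first $m$ stages can be carried out, as on $\mathbb Z^2$, within distance $10\ell_m$ of $U$. With probability tending to one as $m\to\infty$, this neighbourhood contains no point of $A_m$. On the complementary event we use $G\ge0$.

Keep only the boundaries of the faces that touch $U$. They form a connected graph whose cycles enclose no active face. On this graph $\omega=d\phi$ for a real field $\phi$ with $\theta=\phi$ modulo $2\pi$.

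An open edge starting at $u$ has $c_e\ge cK'/X_u$. Now let $e$ be a deleted edge starting at $u$, inside a face $\mathsf f$ last enlarged at stage $j$. Its endpoints are joined by a path of length at most $C\ell_j^2$ in the boundary of $\mathsf f$.

Let $j'\ge j$ be the largest index that contributes to $X_u$. Every edge of this boundary has conductance at least $K'2^{-j'-3}$, while $X_u\ge\ell_{j'}^5\ge2^{j'}\ell_j^4$. By the Cauchy–Schwarz inequality,
$$\frac{K'}{X_u}(d\phi_e)^2\le\frac C{\ell_j^2}\sum_{e'\in\partial\mathsf f}c_{e'}(d\phi_{e'})^2 .$$
The face contains at most $C\ell_j^2$ edges, and each open edge borders at most two faces. Summing gives
$$cK'\,\mathcal E(\nabla\phi)\le\sum_ec_e(d\phi_e)^2 .$$
Integrate out the variables that do not occur in $\mathcal E$. By Lemma 1, the correlation of the final state is at least $G^X(x,y)$ as soon as $cK'\ge\kappa$. Letting $m\to\infty$ proves Property 3. ∎
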